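\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\Q{\mathbb{Q}}
\def\C{\mathbb{C}} \def\T{\mathbb{T}}
\def\Hs{\mathscr{H}} \def\B{\mathcal{B}} \def\U{\mathcal{U}} \def\V{\mathcal{V}}
\def\la{\langle} \def\ra{\rangle} \def\ls{\lesssim} \def\wt{\widetilde}
\def\be{\begin{equation}} \def\ee{\end{equation}}

\begin{document}
\title{Unbounded Sobolev orbits and the role of lower order terms for quadratic Schr\"odinger systems on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
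We study the transfer of energy to high frequencies for the system of second harmonic generation
\[
\left\{\begin{array}{l}
iu_t+\Delta u=2\bar u v,\\
iv_t+\kappa\Delta v-\beta v=u^2,
\end{array}\right.
\]
on the square two-dimensional torus and on rational rectangular tori. Its solutions are global and bounded in $H^1\times H^1$. For every $1<s<2$ we prove the following.
\begin{itemize}
\item If $\beta=0$ and $\kappa$ belongs to an explicit dense subset of $(\frac12,\infty)$, then Baire generic data in $H^s\times H^s$, of any size, have unbounded orbits. The norm exceeds a positive power of $\log t$ along a sequence of times.
\item The lower order term $\beta v$ switches the mechanism off. For these $\kappa$, waves of frequency $N$ leave the linear regime at times $N^{s+o(1)}$ when $\beta=0$. For all $\beta$ outside a discrete set they remain linear for a strictly larger power of $N$.
\end{itemize}
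The first result answers Bourgain's question on unbounded Sobolev orbits for this system, in the stated range of parameters. The proof measures the shift of the resonance function caused by lower order terms, and it embeds the Toda lattice in the resonant dynamics.
\end{abstract}

{\small\noindent 2020 Mathematics Subject Classification. 35Q55; 35B34; 37K45.

\noindent Key words and phrases. Quadratic Schr\"odinger systems; Growth of Sobolev norms; Lower order terms; Resonance function; Toda lattice.}

\tableofcontents

\section{Introduction}

The growth of Sobolev norms for the cubic Schr\"odinger equation
\be\label{NLS}
iu_t+\Delta u=|u|^2u,\qquad x\in\T^2,
\ee
has been studied for three decades. The conservation laws control the $H^1$ norm, so growth of the $H^s$ norm with $s>1$ means that energy reaches ever higher frequencies. Polynomial upper bounds go back to Bourgain \cite{Bou96} and Staffilani \cite{Sta97}, and Bourgain \cite{Bou00} asked whether such Hamiltonian equations have unbounded orbits. Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} obtained growth by an arbitrarily large finite factor; see also \cite{GK15,GHP16}. Unbounded orbits were then found for truncated nonlinearities \cite{Han14}, on $\R\times\T^2$ \cite{HPTV}, and for the Szeg\H{o} equation \cite{GG17}. Very recently Chen constructed them for the half-wave equation \cite{Che26a} and for \eqref{NLS} on the square torus \cite{Che26b}. The latter paper gives, for every $s>1$, arbitrarily small data whose $H^s$ norm tends to infinity.

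A further question is whether unbounded orbits are typical. Hani \cite{Han14} observed that they are Baire generic as soon as large finite growth can be produced near a dense set of data. The difficulty is that the growth mechanism must then operate on top of a solution of size one whose long time behavior is unknown. Generic unboundedness is known for the Szeg\H{o} equation \cite{GG17} and for the two-dimensional Euler equation \cite{AS26}.

We consider both questions for the quadratic Schr\"odinger system
\be\label{SHG}
\left\{\begin{array}{rcl}
iu_t+\Delta u&=&2\bar u v,\\
iv_t+\kappa\Delta v-\beta v&=&u^2,\\
(u,v)|_{t=0}&=&U_0\in\Hs^s,
\end{array}\right.
\qquad x\in\T^2_D,\quad t\in\R,
\ee
where $\kappa>0$, $\beta\in\R$ and $U=(u,v)$ is complex valued. Here $D$ is a positive integer,
\[
\T^2_D=(\R/2\pi\Z)\times(\R/2\pi D^{-1/2}\Z),\qquad \Hs^s=H^s(\T^2_D)\times H^s(\T_D^2),
\]
so $D=1$ gives the square torus. System \eqref{SHG} is the standard model of second harmonic generation in a quadratic medium \cite{BDST,CDS16}. The parameter $\kappa$ is the ratio of the dispersions and $\beta$ is the phase mismatch. We refer to \cite{AL07,HOT13,CD26} for its Cauchy problem in various settings. The quantities
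\be\label{cons}
\int|u|^2+2|v|^2,\qquad \int|\nabla u|^2+\kappa|\nabla v|^2+\beta|v|^2+2\,\mathrm{Re}(u^2\bar v)
\ee
are conserved. For $s>1$ the problem is globally well-posed and every orbit is bounded in $\Hs^1$ (see the appendix). The constructions quoted above for \eqref{NLS} do not apply to \eqref{SHG}, whose resonances involve three waves. To the best of our knowledge, even growth by an arbitrarily large finite factor was not known for it.

\begin{definition}
The number $\kappa$ is \emph{admissible} if $\kappa>\frac12$, $\kappa\ne1$, and $2\kappa-1=x^2+Dy^2$ for some $x,y\in\Q$.
\end{definition}

For every $D$ the admissible numbers are dense in $(\frac12,\infty)$. On the square torus they include $\frac58$, $\frac32$, $\frac52$ and $3$. Every rational $\kappa>\frac12$ other than $1$ is admissible for some $D$. Our main result is the following.

\begin{theorem}\label{Thm-main}
Let $1<s<2$ and $\beta=0$ in \eqref{SHG}.
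\begin{itemize}
\item[(a)] If $\kappa$ is admissible, then there is $c=c(s,\kappa,D)>0$ such that the data $U_0$ with
\[
\limsup_{t\to+\infty}\frac{\|U(t)\|_{\Hs^s}}{(\log t)^c}=\infty
\]
form a dense $G_\delta$ subset of $\Hs^s$.
\item[(b)] For every $\kappa$ in a dense $G_\delta$ subset of $(\frac12,\infty)$, the data with $\sup_{t\ge0}\|U(t)\|_{\Hs^s}=\infty$ form a dense $G_\delta$ subset of $\Hs^s$.
\end{itemize}
\end{theorem}

The lower order term $\beta v$ has no influence on the local theory in $\Hs^s$, but it changes the time scale on which high frequencies interact. Let $S(t)$ be the linear flow of \eqref{SHG}. For fixed $s$, let $\sigma^*(\kappa,\beta)$ be the supremum of those $\sigma>0$ for which, for every $R>0$,
\be\label{sigma}
\lim_{N\to\infty}\ \sup_{U_0}\ \sup_{0\le t\le N^\sigma}\|U(t)-S(t)U_0\|_{\Hs^s}=0 .
\ee
Here $U_0$ runs over the data with $\|U_0\|_{\Hs^s}\le R$ and Fourier support in $\{|k|\ge N\}$.

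\begin{theorem}\label{Thm-auxi}
Let $1<s<2$, and let $\kappa=n/q\neq1$ with positive integers $n,q$.
\begin{itemize}
\item[(a)] If $q\beta\notin\Z$, or if $\kappa\le\frac12$ and $\beta<0$, then $\sigma^*(\kappa,\beta)\ge\min\{2,2s-1\}>s$.
\item[(b)] For every $\beta$ one has $\sigma^*(\kappa,\beta)\ge s$. If $\kappa$ is admissible, then $\sigma^*(\kappa,0)=s$.
\end{itemize}
\end{theorem}

Several lower order terms can compensate each other. Consider
\be\label{gSHG}
iu_t+\Delta u-\beta_1u=2\bar uv,\qquad iv_t+\kappa\Delta v+i\delta\cdot\nabla v-\beta_2v=u^2 ,
\ee
and let $\Lambda=\Z\times\sqrt D\,\Z$ be the frequency lattice of $\T^2_D$.

\begin{corollary}\label{Cor}
Let $\delta=2(2\kappa-1)\theta$ with $\theta\in\Lambda$. Then Theorem \ref{Thm-main}(a) and Theorem \ref{Thm-auxi} hold for \eqref{gSHG}, with $\beta$ replaced by $\beta_2-2\beta_1-2(2\kappa-1)|\theta|^2$.
\end{corollary}

We do not decide whether \eqref{SHG} has unbounded orbits when $\beta\ne0$, $\kappa=1$ or $\kappa\le\frac12$, or for data in $\Hs^s$ with $s\ge2$. We also do not claim that the norm tends to infinity along all times.

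We now describe the proofs. Theorem \ref{Thm-auxi}(a) uses an idea from the work of Yang, Li and Zhang \cite{YLZ} on Majda--Biello systems. They showed that a lower order term is negligible or decisive according to how it shifts the resonance function near the zeros of its principal part. The resonance function of \eqref{SHG} is
\be\label{Phi}
\Phi(k,l)=Q(k,l)-\beta,\qquad
Q(k,l)=|k|^2+|l|^2-\kappa|k+l|^2=\tfrac12\big(|k-l|^2-(2\kappa-1)|k+l|^2\big).
\ee
This is the planar version of the function analyzed in \cite{YLZ}, with $2\kappa-1$ in the place of their $\frac{4-\alpha}{3\alpha}$. Their double root corresponds to $\kappa=\frac12$, and their two simple roots become a circle. We consider long time dynamics, and two different lower order terms.

\begin{itemize}
\item If $\beta=0$, the zeros of $\Phi$ form a cone. Waves of frequency $N$ and of size one in $\Hs^s$ exchange energy through these zeros at the rate $N^{-s}$. The exchange tolerates shifts of $\Phi$ that are smaller than $N^{-s}$.
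\item If $q\beta\notin\Z$, the term $\beta v$ shifts $\Phi$ by a fixed amount and removes all its zeros. This gives Theorem \ref{Thm-auxi}(a).
\item The low frequency part of the solution acts on the high frequencies as another lower order term, with unknown variable coefficients of size one. For $\kappa\neq1$ it only couples waves whose time frequencies differ by about $N^2$, so the shift it causes is $O(N^{-2})$. This is negligible when $s<2$, and it is the reason why the cascade survives on top of an arbitrary solution.
\end{itemize}

Two more ingredients are needed. First, the background may contain frequencies comparable to $N$. We place the cascade on $N\Lambda$, where $N$ is a power of a prime that is inert in $\Q(\sqrt{-D})$. No resonance connects this sublattice with its complement. Second, we construct a finite set of frequencies on which the resonant system is exactly the Toda lattice, whose sorting property \cite{Mos75} performs the transfer.

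The reduction to a finite set organized in generations is modeled on \cite{CKSTT}, and the Baire argument is that of \cite{Han14}. The normal form is of the type introduced by Shatah \cite{Sha85}. As in \cite{MM24}, we may assume an a priori bound, because otherwise the norm has already grown.

Section \ref{Sec-bilin} contains the bilinear estimates and the normal form. Theorem \ref{Thm-main} is proved in Section \ref{Sec-main}. Theorem \ref{Thm-auxi} and Corollary \ref{Cor} are proved in Section \ref{Sec-auxi}.

\section{Bilinear Estimates}\label{Sec-bilin}

Throughout this section $\kappa=n/q\ne1$ is a positive rational number, $\beta\in\R$ and $s>1$. Constants may depend on $\kappa,\beta,D$ and on the exponents, but not on time.

\subsection{Preliminaries}

Put $\la k\ra=\max\{1,|k|\}$. For a pair $X=(a,b)$ of sequences on $\Lambda$, let
\[
\|X\|_s^2=\sum_{k\in\Lambda}\la k\ra^{2s}\big(|a_k|^2+|b_k|^2\big),
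\]
and let $h^s$ be the corresponding space. We norm $\Hs^s$ by the $h^s$ norm of the Fourier coefficients. Write
\[
u=\sum_k a_k(t)e^{-it|k|^2}e^{ik\cdot x},\qquad v=\sum_p b_p(t)e^{-it(\kappa|p|^2+\beta)}e^{ip\cdot x},
\]
and call $Z=(a,b)$ the profile of $U$. Then $\|Z(t)\|_s=\|U(t)\|_{\Hs^s}$.

For $m:\Lambda^2\to\C$, $X=(a,b)$ and $Y=(\wt a,\wt b)$, let $\B_m(X,Y)$ be the pair of sequences
\[
k\mapsto-2i\sum_{l}m(k,l)e^{it\Phi(k,l)}\,\overline{a_l}\,\wt b_{k+l},\qquad
p\mapsto-i\sum_{k+l=p}\overline{m(k,l)}\,e^{-it\Phi(k,l)}a_k\wt a_l .
\]
This operator is bilinear over $\R$, and \eqref{SHG} reads $Z'=\B_1(Z,Z)$. If $m$ vanishes where $\Phi=0$, we set $m^\sharp=m/(i\Phi)$, extended by zero. For $X\in C^1_th^s$ and for the multipliers used below,
\be\label{ibp}
\B_m(X,X)=\frac{d}{dt}\B_{m^\sharp}(X,X)-\B_{m^\sharp}(X',X)-\B_{m^\sharp}(X,X').
\ee
This holds at each frequency, where all the series converge locally uniformly in $t$ by the Cauchy--Schwarz inequality.

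Let $k^*=\max\{|k|,|l|,|k+l|\}$. We call $(k,l)$ \emph{unbalanced} if
\[
\min\{\la k\ra,\la l\ra,\la k+l\ra\}\le c_0k^*,
\]
where $c_0\in(0,1)$ is given by Lemma \ref{Lem-unbal} below, and \emph{balanced} otherwise. For balanced pairs $\la k\ra\sim\la l\ra\sim\la k+l\ra$. We call $(k,l)$ \emph{resonant} if $\Phi(k,l)=0$; by Lemma \ref{Lem-unbal} such pairs are balanced. Let $m_0$, $m_1$, $m_2$ be the indicator functions of the resonant pairs, the unbalanced pairs and the remaining pairs. Thus $m_0+m_1+m_2=1$, and $\B_{m_0}$ does not depend on $t$.

\begin{proposition}\label{Prop-bilin}
Let $s_1,s_2\in\R$ and $\varepsilon>0$. Then
\begin{align}
\|\B_m(X,Y)\|_s&\ls\|X\|_s\|Y\|_s &&\text{if }|m|\le1,\label{b1}\\
\|\B_{m_1^\sharp}(X,Y)\|_{s+2}&\ls\|X\|_s\|Y\|_s,\label{b2}\\
\|\B_m(X,Y)\|_{s_1+s_2-1}&\ls\|X\|_{s_1}\|Y\|_{s_2}&&\text{if }m\in\{m_0,m_2\},\label{b3}\\
\|\B_m(X,Y)\|_{s_1+s_2-\varepsilon}&\ls\|X\|_{s_1}\|Y\|_{s_2}&&\text{if }m\in\{m_0,m_2^\sharp\},\label{b4}\\
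\|\B_{m_0}(X,Y)\|_s+\|\B_{m_0}(Y,X)\|_s&\ls\|X\|_{\ell^1}\|Y\|_s.\label{b5}
\end{align}
\end{proposition}

The proof uses two facts about the resonance function.

\begin{lemma}\label{Lem-unbal}
If $c_0$ is small enough, then $|\Phi(k,l)|\ge c_0(k^*)^2$ for every unbalanced pair.
\end{lemma}

\begin{proof}
On the compact set $\{k^*=1\}\subset\R^4$, the form $Q$ equals $1-\kappa\ne0$ where $k=0$ or $l=0$, and it equals $2$ where $k+l=0$. By continuity and homogeneity there is $c\in(0,1)$ such that $|Q|\ge2c(k^*)^2$ whenever $\min\{|k|,|l|,|k+l|\}\le ck^*$. Take $c_0\le c$ with $|\beta|c_0^2\le c$. An unbalanced pair has $k^*\ge1/c_0$, so $|\beta|\le c(k^*)^2$ and $|\Phi|\ge c(k^*)^2$.
\end{proof}

\begin{lemma}\label{Lem-count}
Let $j\in\Lambda$, $\lambda\in\R$ and $\varepsilon>0$. The number of balanced pairs with $\Phi(k,l)=\lambda$ and with $k=j$ or $k+l=j$ is $O(\la j\ra^\varepsilon)$, uniformly in $\lambda$.
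\end{lemma}

\begin{proof}
We have
\begin{align*}
q(q-n)Q(k,l)&=|(q-n)l-nk|^2+\big((q-n)^2-n^2\big)|k|^2,\\
2Q(k,l)&=|k-l|^2+(1-2\kappa)|k+l|^2 .
\end{align*}
Hence in both cases the pair is determined by a point $\zeta\in\Lambda$ with $|\zeta|\ls\la j\ra$ whose modulus is prescribed. By the classical divisor bound, an integer $M\geq1$ has $O(M^{\varepsilon/2})$ representations as $x^2+Dy^2$ with $x,y\in\Z$.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-bilin}}

Since $s>1$, we have $h^s\subset\ell^1$, and \eqref{b1} follows from Young's inequality. By Lemma \ref{Lem-unbal}, $|m_1^\sharp|\ls\la j\ra^{-2}$, where $j$ is the output frequency. This gives \eqref{b2}. For resonant pairs the weight of the output is comparable to the weight of either input, so Young's inequality also gives \eqref{b5}.

Now let $m$ be supported on balanced pairs. Suppose that the sum of $|m|^2$ over the pairs with output frequency $j$ is $O(\la j\ra^{2\vartheta})$. By the Cauchy--Schwarz inequality,
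\[
\la j\ra^{2(s_1+s_2-\vartheta)}|\B_m(X,Y)_j|^2\ls\sum\la j_1\ra^{2s_1}|X_{j_1}|^2\la j_2\ra^{2s_2}|Y_{j_2}|^2,
\]
where the sum is over $j_2\pm j_1=j$. Summing in $j$ gives $\|\B_m(X,Y)\|_{s_1+s_2-\vartheta}\ls\|X\|_{s_1}\|Y\|_{s_2}$.

There are $O(\la j\ra^2)$ balanced pairs with output $j$, so \eqref{b3} follows with $\vartheta=1$. The values of $\Phi$ lie in $q^{-1}\Z-\beta$, and $\sum\lambda^{-2}<\infty$ over the nonzero elements $\lambda$ of this set. Hence Lemma \ref{Lem-count} allows $\vartheta=\varepsilon$ for $m_0$ and $m_2^\sharp$. This proves \eqref{b4}. \qed

\subsection{The normal form}

The next statement requires no smallness. It says that at frequency $N$ all nonresonant interactions act at a rate $O(N^{-\gamma})$ with $\gamma>s$.

\begin{proposition}\label{Prop-nf}
Let $1<s<2$, $s<\gamma<\min\{2,2s-1\}$ and $K\ge1$. Suppose that the profile of a solution of \eqref{SHG} satisfies $\|Z(t)\|_s\le K$ on $[0,T]$. Then on this interval
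\be\label{nf}
Z(t)=Z(0)+\int_0^t\B_{m_0}(Z,Z)\,dt'+E_1(t)+E_2(t),
\ee
where $\|E_1(t)\|_{s+1}\ls K^5$ and $\|E_2(t)\|_{s+\gamma}\ls K^5t$.
\end{proposition}

\begin{proof}
We first remove the unbalanced interactions. By \eqref{b1}, $\|Z'\|_s\ls K^2$. Put
\[
F_1=\B_{m_1^\sharp}(Z,Z),\qquad R_1=-\B_{m_1^\sharp}(Z',Z)-\B_{m_1^\sharp}(Z,Z'),\qquad W=Z-F_1 .
\]
By \eqref{b2}, $\|F_1\|_{s+2}\ls K^2$ and $\|R_1\|_{s+2}\ls K^3$. By \eqref{ibp},
\be\label{W}
W'=\B_{m_0}(Z,Z)+\B_{m_2}(Z,Z)+R_1 .
\ee
Since $2s-1\le s+2$, estimate \eqref{b3} yields
\[
\|W\|_s\ls K^2,\qquad\|W'\|_{2s-1}\ls K^3 .
\]
Thus $W'$ is smoother than $Z'$, and we use $W$ in the second step.

The difference
\[
R_2=\B_{m_2}(Z,Z)-\B_{m_2}(W,W)=\B_{m_2}(F_1,Z)+\B_{m_2}(W,F_1)
\]
satisfies $\|R_2\|_{2s+1}\ls K^4$ by \eqref{b3}. By \eqref{ibp}, $\B_{m_2}(W,W)=F_2'+R_3$ with
\[
F_2=\B_{m_2^\sharp}(W,W),\qquad R_3=-\B_{m_2^\sharp}(W',W)-\B_{m_2^\sharp}(W,W').
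\]
Estimate \eqref{b4} with $\varepsilon=2s-1-\gamma$ gives $\|F_2\|_{\gamma+1}\ls K^4$ and $\|R_3\|_{s+\gamma}\ls K^5$.

Inserting this in \eqref{W}, we obtain \eqref{nf} with
\[
E_1(t)=(F_1+F_2)(t)-(F_1+F_2)(0),\qquad E_2(t)=\int_0^t(R_1+R_2+R_3)\,dt' .
\]
The bounds follow because $s+2$ and $\gamma+1$ exceed $s+1$, while $s+2$ and $2s+1$ exceed $s+\gamma$.
\end{proof}

\section{Proof of Theorem \ref{Thm-main}}\label{Sec-main}

Until Section \ref{Sub-b} we assume that $\beta=0$, $1<s<2$ and $\kappa=n/q$ is admissible. We identify $\R^2$ with $\C$, so that $\Lambda$ becomes the ring $\Z[\sqrt{-D}]$. Put $\rho=\sqrt{2\kappa-1}$. Then $\rho\notin\{0,1\}$, and $\rho=|r|$ for some $r\in\Q(\sqrt{-D})$. Constants do not depend on the integers $L$ and $N$ introduced below.

Let
\[
\Gamma=\{z\in\C:|2z-1|=\rho\},\qquad\Gamma'=\{(1-z)/z:z\in\Gamma\}.
\]
The circle $\Gamma$ is invariant under $z\mapsto1-z$, and it contains none of $0,\frac12,1$. In particular $1\notin\Gamma'$. By \eqref{Phi}, if $Q(k,l)=0$ and $(k,l)\ne(0,0)$, then $k$, $l$ and $k+l$ are all nonzero. For such frequencies,
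\be\label{res}
Q(k,l)=0\iff\frac{k}{k+l}\in\Gamma\iff\frac lk\in\Gamma' .
\ee

We first construct a growing solution of the resonant system
\be\label{RS}
G'=\B_{m_0}(G,G),
\ee
and then transfer it to \eqref{SHG}.

\subsection{The set of frequencies}

Fix $L\ge1$. To each binary word $w$ of length $|w|<L$ we attach two parameters $z_w,\wt z_w\in\Gamma$. For words of length at most $L$ define
\[
A_\emptyset=1,\qquad A_{w0}=A_wz_w,\qquad A_{w1}=A_w(1-z_w),
\]
and define $\wt A_w$ in the same way from the $\wt z_w$. To a \emph{label} $(w,\omega)$ we associate the nonzero frequency $[w,\omega]=A_w\wt A_\omega$. Set
\begin{align*}
\V_j&=\{[w,\omega]:|w|=j,\ |\omega|=L-j\},&&0\le j\le L,\\
\U_j&=\{[w,\omega]:|w|=j,\ |\omega|=L+1-j\},&&1\le j\le L,
\end{align*}
and let $\V$ and $\U$ be the respective unions. They will carry $v$ and $u$. Altogether there are $(3L+1)2^L\le8^L$ labels.

For $[w,\omega]\in\V_j$ we call
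\[
\{[w0,\omega],[w1,\omega]\}\subset\U_{j+1}\quad(j<L),\qquad\{[w,\omega0],[w,\omega1]\}\subset\U_j\quad(j>0)
\]
its \emph{families}. Each of them has sum $[w,\omega]$ and is resonant by \eqref{res}. Each label of $\U_j$ belongs to exactly two families, one with sum in $\V_{j-1}$ and one with sum in $\V_j$.

\begin{lemma}\label{Lem-set}
There are constants $C>1$ and $0<\mu_0<\mu_1$ such that for every $L$ the parameters can be chosen with the following properties.
\begin{itemize}
\item[(i)] Different labels give different frequencies.
\item[(ii)] If $Q(k,l)=0$, $k\in\U$, and either $l\in\U$ or $k+l\in\V$, then $\{k,l\}$ is a family.
\item[(iii)] $\sum_{p\in\V_0}|p|^{2s}\le\mu_0^L$, $\ \sum_{p\in\V_L}|p|^{2s}\ge\mu_1^L$, and $|k|\le C^L$ on $\U\cup\V$.
\item[(iv)] There is a positive integer $d\le\exp(C^L)$ with $d(\U\cup\V)\subset\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the candidates.} On $\Gamma$ we have $|z|^2+|1-z|^2=\kappa$, and $|z|$ is not constant. By strict convexity, $f(z)=|z|^{2s}+|1-z|^{2s}$ is not constant on $\Gamma$. The map
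\[
z(t)=\frac12\Big(1+r\,\frac{1+t\sqrt{-D}}{1-t\sqrt{-D}}\Big),\qquad t\in\R,
\]
parametrizes $\Gamma$ minus a point. So there are $0<\mu_0<\mu_1$ and bounded open intervals $I,\wt I$ with $f(z(t))>\mu_1$ on $I$ and $f(z(t))<\mu_0$ on $\wt I$.

Take an integer $M\sim64^L$ so large that each interval contains more than $5\cdot64^L$ fractions $j/M$. We shall choose each $z_w$ among the points $z(j/M)$ with $j/M\in I$, and each $\wt z_w$ among those with $j/M\in\wt I$. Then (iii) follows by induction on the length of the words.

Each candidate falls into $\Lambda$ after multiplication by a positive integer of size $O(M^2)$. Let $d$ be the product of these integers over all parameters, of which there are fewer than $2^{L+1}$. A parameter occurs at most once in a product $[w,\omega]$. Hence $d[w,\omega]\in\Lambda$ and $\log d\ls L2^L$, which gives (iv).

\emph{Step 2: the conditions.} Take two different labels and cancel the factors coming from common prefixes. The quotient of the two frequencies has the form
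\be\label{quot}
\varphi_1(t_1)\cdots\varphi_h(t_h),\qquad h\ge1,
\ee
where $t_1,\dots,t_h$ are different parameters and each $\varphi_i(z)$ is one of
\[
z,\quad1-z,\quad\frac1z,\quad\frac1{1-z},\quad\frac{1-z}z,\quad\frac z{1-z}.
\]
If $h=1$, then the labels have one word in common. Of the two other words, either one extends the other by a letter, or they have equal length and differ only in the last letter.

We require that every quotient \eqref{quot} be different from $1$, and that it lie outside $\Gamma\cup\Gamma'$ whenever $h\ge2$. The first requirement is (i). To deduce (ii), let $Q(k,l)=0$ and $k\in\U$.
\begin{itemize}
\item If $k+l\in\V$, then $k/(k+l)\in\Gamma$, so $h=1$. The total length of the label of $k$ exceeds that of $k+l$ by one. Hence $k$ belongs to a family of $k+l$.
\item If $l\in\U$, then $l/k\in\Gamma'$, so $l\ne k$ and $h=1$. The total lengths agree. Hence $\{k,l\}$ is a family.
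\end{itemize}

\emph{Step 3: the choice.} Each of the six maps sends $\Gamma$ bijectively onto a circle. The centers of these circles are
\[
\frac12,\qquad\frac2{1-\rho^2},\qquad\frac{1+\rho^2}{1-\rho^2},
\]
and none of them is zero. We choose the parameters one at a time, and list the $t_i$ in \eqref{quot} in the order in which they are chosen.

Let $h\ge2$ and $\Pi=\prod_{i<h}\varphi_i(t_i)$. Comparing centers, we see that the circle $\Pi\varphi_h(\Gamma)$ equals $\Gamma$ or $\Gamma'$ for at most two values of $\Pi$. We avoid them by excluding at most two values of $t_{h-1}$. The circle then meets $\Gamma\cup\Gamma'$ in at most four points, which excludes at most four values of $t_h$. For any $h$, the value $1$ of the quotient excludes at most one more value of $t_h$.

Thus an ordered pair of labels excludes at most five values of any given parameter. There are at most $64^L$ such pairs, so a candidate is always left.
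\end{proof}

\subsection{Reduction to the Toda lattice}

\begin{proposition}\label{Prop-res}
There are $g>1$ and $C_0>1$ with the following property. For every $L\ge1$, system \eqref{RS} has a solution $G$, supported in a fixed finite subset of $\Lambda\setminus\{0\}$, and there is a time $0\le\tau_L\le\exp(C_0^L)$, such that
\[
\|G(0)\|_s\le2g^{-L},\qquad\|G(\tau_L)\|_s\ge\tfrac12g^L,\qquad\int_0^{\tau_L}\|G(\tau)\|_{\ell^1}\,d\tau\le C_0^L .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the reduction.} With real unknowns $x_j(\tau)$ and $y_j(\tau)$, define $G^0=(a,b)$ by
\[
a_k=\sqrt2\,i^{\,j+1}x_j\quad(k\in d\,\U_j),\qquad b_p=i(-1)^jy_j\quad(p\in d\,\V_j),
\]
and let all other coefficients vanish. By Lemma \ref{Lem-set}(ii) and the symmetry of $Q$, only the families, dilated by $d$, contribute to $\B_{m_0}(G^0,G^0)$. So the equations outside the support are satisfied. For $k\in d\,\U_j$ and $p\in d\,\V_j$ the equations are
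\begin{align*}
a_k'&=-2i\cdot\sqrt2\,(-i)^{j+1}x_j\cdot i(-1)^{j-1}(y_{j-1}-y_j),\\
b_p'&=-2i\cdot2(-1)^{j+1}(x_j^2-x_{j+1}^2),
\end{align*}
where $x_0=x_{L+1}=0$. Hence $G^0$ solves \eqref{RS} if and only if
\be\label{Toda}
x_j'=2x_j(y_{j-1}-y_j)\quad(1\le j\le L),\qquad y_j'=4(x_j^2-x_{j+1}^2)\quad(0\le j\le L).
\ee
This is the open Toda lattice in the variables of Flaschka \cite{Fla74}. We take
\[
y_0(0)=1,\qquad y_j(0)=0,\qquad x_j(0)=\eta\qquad(1\le j\le L).
\]
Here $\eta=C^{-L}$, with $C$ so large that $L\eta^2\le1$ and $2\eta^2\sum_{k\in\U}|k|^{2s}\le\mu_0^L$. The sum $\sum y_j^2+2\sum x_j^2$ is conserved, so the solution is global and $|x_j|,|y_j|\le2$.

\emph{Step 2: the transfer.} We use Moser's solution of \eqref{Toda}, see \cite{Mos75}, and include the short computation. Let $J$ be the symmetric tridiagonal matrix, indexed by $0,\dots,L$, with $J_{jj}=y_j$ and $J_{j,j-1}=x_j$. Let $\Omega$ be the antisymmetric tridiagonal matrix with $\Omega_{j,j-1}=2x_j$. Then \eqref{Toda} reads $J'=\Omega J-J\Omega$. So $J=OJ_0O^T$, where $J_0=J(0)$ and the orthogonal matrix $O$ solves $O'=\Omega O$, $O(0)=\mathrm{Id}$.

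Since $\Omega^Te_L=2x_Le_{L-1}=2(J-y_L)e_L$, the unit vector $\xi=O^Te_L$ satisfies $\xi'=2(J_0-y_L)\xi$. The entries of $J_0$ are nonnegative. Therefore, for $\tau\ge\frac12$,
\[
\exp\Big(2\int_0^\tau y_L\Big)=|e^{2\tau J_0}e_L|\ge\big(e^{(2\tau-1)J_0}\big)_{00}\big(e^{J_0}\big)_{0L}\ge e^{2\tau-1}\frac{\eta^L}{L!}.
\]
For $\tau=1+\log(L!\,\eta^{-L})$ the right-hand side equals $e^\tau$. Thus $y_L(\tau^0)\ge\frac12$ at some time $0\le\tau^0\ls L^2$. By Lemma \ref{Lem-set}(iii),
\[
\|G^0(0)\|_s^2\le2d^{2s}\mu_0^L,\qquad\|G^0(\tau^0)\|_s^2\ge\tfrac14d^{2s}\mu_1^L .
\]

\emph{Step 3: scaling.} Put $g=(\mu_1/\mu_0)^{1/4}$ and $\lambda=d^{-s}(\mu_0\mu_1)^{-L/4}$. Then $G(\tau)=\lambda G^0(\lambda\tau)$ solves \eqref{RS} and has the stated norms at $0$ and at $\tau_L=\tau^0/\lambda$. The bound on $\tau_L$ follows from Lemma \ref{Lem-set}(iv). Finally,
\[
\int_0^{\tau_L}\|G\|_{\ell^1}\,d\tau=\int_0^{\tau^0}\|G^0\|_{\ell^1}\,d\tau\ls L^28^L .\qedhere
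\]
\end{proof}

\subsection{Instability near every trigonometric polynomial}

By Dirichlet's theorem there is a prime $P>2q+n$ with $P\equiv-1\pmod{4D}$. We fix one. By quadratic reciprocity $-D$ is not a square modulo $P$. Hence, for $k\in\Lambda$,
\be\label{inert}
P\text{ divides }|k|^2\quad\Longrightarrow\quad k\in P\Lambda .
\ee

\begin{lemma}\label{Lem-iso}
Let $N$ be a power of $P$, and let $k,l\in\Lambda$ satisfy $Q(k,l)=0$. If one of $k$, $l$, $k+l$ belongs to $N\Lambda$, then all three do.
\end{lemma}

\begin{proof}
We reduce the identity $q(|k|^2+|l|^2)=n|k+l|^2$ modulo $P$. If $k\in P\Lambda$, it gives $(q-n)|l|^2\equiv0$, so $l\in P\Lambda$ by \eqref{inert}. The case $l\in P\Lambda$ is symmetric. If $k+l\in P\Lambda$, it gives $2q|k|^2\equiv0$, so $k,l\in P\Lambda$. For higher powers of $P$, divide by $P$ and repeat.
\end{proof}

\begin{proposition}\label{Prop-inst}
Let $U_*$ be a pair of trigonometric polynomials, and let $L$ be sufficiently large, depending on $U_*$. Let $N\ge\exp((2C_0)^L)$ be a power of $P$. Then there is $V_0$, with Fourier support in $\{|k|\ge N\}$ and $\|V_0\|_{\Hs^s}\le2g^{-L}$, such that the solution of \eqref{SHG} with data $U_*+V_0$ satisfies
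\[
\sup_{0\le t\le\tau_LN^s}\|U(t)\|_{\Hs^s}>\tfrac14g^L .
\]
\end{proposition}

\begin{proof}
Let $G$ be given by Proposition \ref{Prop-res}. Let $V_0$ have the Fourier coefficient $N^{-s}G_k(0)$ at $Nk$, for $k\in\Lambda\setminus\{0\}$, and no other frequencies. Then $\|V_0\|_{\Hs^s}=\|G(0)\|_s$. Suppose that the conclusion fails, so that $\|Z(t)\|_s\le K:=g^L/4$ on $[0,\tau_LN^s]$.

Define an operator $\mathcal R$ by $(\mathcal RY)_k=N^sY_{Nk}$ for $k\ne0$ and $(\mathcal RY)_0=0$. Then
\be\label{R}
\|\mathcal RY\|_s\le N^{-\vartheta}\|Y\|_{s+\vartheta}\qquad(\vartheta\ge0).
\ee
A resonant pair other than $(0,0)$ does not involve the frequency zero. Hence Lemma \ref{Lem-iso} and the homogeneity of $Q$ give
\[
\mathcal R\,\B_{m_0}(Z,Z)=N^{-s}\B_{m_0}(\mathcal RZ,\mathcal RZ).
\]
Put $X(\tau)=\mathcal RZ(N^s\tau)$. For large $L$ all frequencies of $U_*$ have modulus less than $N$, so $X(0)=G(0)$.

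Fix $\gamma$ as in Proposition \ref{Prop-nf} and put $\nu=\gamma-s\in(0,1)$. Applying $\mathcal R$ to \eqref{nf} and using \eqref{R}, we find, for $0\le\tau\le\tau_L$,
\[
X(\tau)=G(0)+\int_0^\tau\B_{m_0}(X,X)\,d\tau'+\mathcal E(\tau),\qquad\|\mathcal E(\tau)\|_s\ls K^5(1+\tau_L)N^{-\nu}.
\]
By \eqref{b1} and \eqref{b5}, the difference $Y=X-G$ satisfies
\[
\|Y(\tau)\|_s\le\|\mathcal E(\tau)\|_s+C\int_0^\tau\big(\|G\|_{\ell^1}+\|Y\|_s\big)\|Y\|_s\,d\tau' .
\]
As long as $\|Y\|_s\le(1+\tau_L)^{-1}$, Gronwall's inequality gives
\[
\|Y(\tau)\|_s\le CK^5(1+\tau_L)N^{-\nu}\exp\big(C(C_0^L+1)\big).
\]
We have $\log K\ls L$, $\log(1+\tau_L)\ls C_0^L$ and $\log N\ge(2C_0)^L$. So for large $L$ the right-hand side is less than $\frac12(1+\tau_L)^{-1}$. Since $Y$ is continuous and $Y(0)=0$, the bound holds on all of $[0,\tau_L]$. Therefore
\[
\|Z(\tau_LN^s)\|_s\ge\|X(\tau_L)\|_s\ge\tfrac12g^L-1>K,
\]
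which is a contradiction.
\end{proof}

\subsection{Part (a)}

Choose $c>0$ with $(2C_0)^c<g$. For a positive integer $K$ let
\[
\mathcal O_K=\big\{U_0\in\Hs^s:\ \|U(t)\|_{\Hs^s}>K(\log(e+t))^c\ \text{ for some }t\ge0\big\}.
\]
This set is open by Proposition \ref{Prop-gwp}. To see that it is dense, take a pair $U_*$ of trigonometric polynomials. Apply Proposition \ref{Prop-inst} with the smallest permitted $N$, so that $N\le P\exp((2C_0)^L)$. Then $\log(e+\tau_LN^s)\ls(2C_0)^L$, and at some time $t\ge0$ the solution satisfies
\[
\frac{\|U(t)\|_{\Hs^s}}{(\log(e+t))^c}\gtrsim\Big(\frac g{(2C_0)^c}\Big)^L .
\]
Thus $U_*+V_0\in\mathcal O_K$ for large $L$, while $\|V_0\|_{\Hs^s}\le2g^{-L}\to0$.

By Baire's theorem, $\bigcap_K\mathcal O_K$ is a dense $G_\delta$ set. Every solution is bounded on bounded time intervals, so this is exactly the set in part (a). \qed

\subsection{Part (b)}\label{Sub-b}

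Let $(\mathcal D_j)$ be a countable base of nonempty open subsets of $\Hs^s$. For positive integers $j$ and $K$, let $\mathcal K_{j,K}$ be the set of $\kappa>\frac12$ for which some $U_0\in\mathcal D_j$ has $\sup_{t\ge0}\|U(t)\|_{\Hs^s}>K$. This set is open by Proposition \ref{Prop-gwp}. By part (a) it contains all admissible numbers, so it is dense.

Let $\kappa$ belong to the dense $G_\delta$ set $\bigcap_{j,K}\mathcal K_{j,K}$. Then for each $K$ the data with $\sup_{t\ge0}\|U(t)\|_{\Hs^s}>K$ form an open dense set, and Baire's theorem applies again. \qed

\section{Proof of Theorem \ref{Thm-auxi}}\label{Sec-auxi}

Let $U_0$ be as in \eqref{sigma}, and put $K=R+1$. Note that $\|U(t)-S(t)U_0\|_{\Hs^s}=\|Z(t)-Z(0)\|_s$. We write $\Pi_M$ for the restriction to the frequencies $|k|\ge M$.

Both lower bounds come from the following observation. Let $0<\sigma<\vartheta$. Suppose that for all $M\ge1$,
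\be\label{high}
\|\Pi_M(Z(t)-Z(0))\|_s\ls K^5(M^{-1}+tM^{-\vartheta})
\ee
as long as $\|Z\|_s\le K$ on $[0,t]$. Then \eqref{sigma} holds for this $\sigma$.

Indeed, take $M=N^\chi$ with $\sigma/\vartheta<\chi<1$. Then $(1-\Pi_M)Z(0)=0$, and the first conservation law in \eqref{cons} gives
\[
\|(1-\Pi_M)Z(t)\|_s\le M^s\|Z(t)\|_0\ls R\,(M/N)^s .
\]
Hence, as long as $\|Z\|_s\le K$ and $t\le N^\sigma$,
\[
\|Z(t)-Z(0)\|_s\ls K^5\big(N^{-\chi}+N^{\sigma-\chi\vartheta}+N^{-(1-\chi)s}\big).
\]
The right-hand side tends to zero. By continuity, for large $N$ the bound $\|Z\|_s\le K$ persists up to $t=N^\sigma$, and \eqref{sigma} follows.

\subsection{Part (a)}

If $q\beta\notin\Z$, then $\Phi$ has no zeros, because $qQ$ is integer valued. If $\kappa\le\frac12$ and $\beta<0$, then $\Phi\ge-\beta>0$ by \eqref{Phi}. In both cases $m_0=0$. So Proposition \ref{Prop-nf} gives \eqref{high} with $\vartheta=\gamma$, for every $\gamma\in(s,\min\{2,2s-1\})$. \qed

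\subsection{Part (b)}

Let $0<\vartheta<s$. Estimate \eqref{b4} gives $\|\B_{m_0}(Z,Z)\|_{s+\vartheta}\ls K^2$. Together with Proposition \ref{Prop-nf}, this proves \eqref{high}. Hence $\sigma^*(\kappa,\beta)\ge s$.

Now let $\kappa$ be admissible, $\beta=0$ and $\sigma>s$. Apply Proposition \ref{Prop-inst} with $U_*=0$ and a fixed large $L$ such that $g^L\ge8$. For every large power $N$ of $P$ we have $\tau_LN^s\le N^\sigma$. We obtain data of norm at most $1$, with frequencies $|k|\ge N$, whose solution has norm larger than $2$ at some time $t\le N^\sigma$. Since $S(t)$ is an isometry, \eqref{sigma} fails. \qed

\subsection{Proof of Corollary \ref{Cor}}

Define the profile $(a,b)$ with respect to the linear flow of \eqref{gSHG}. It satisfies the same equation as before, with the resonance function
\[
Q(k,l)-\delta\cdot(k+l)-\beta_2+2\beta_1=Q(k+\theta,l+\theta)-\big(\beta_2-2\beta_1-2(2\kappa-1)|\theta|^2\big).
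\]
Hence the sequences $(a_{k-\theta})_k$ and $(b_{p-2\theta})_p$ form the profile of a solution of \eqref{SHG} with the stated value of $\beta$. This translation is an isomorphism of $h^s$ and moves supports by a bounded amount. Both conclusions are therefore preserved. \qed

\appendix
\section{Global well-posedness}

\begin{proposition}\label{Prop-gwp}
Let $s>1$, $\kappa>0$ and $\beta\in\R$. For each $U_0\in\Hs^s$, problem \eqref{SHG} has a unique solution $U\in C(\R;\Hs^s)$, and this solution is bounded in $\Hs^1$. For each $T$, the map $(\kappa,U_0)\mapsto U\in C([-T,T];\Hs^s)$ is continuous.
\end{proposition}

\begin{proof}
The nonlinearity $\mathcal N(U)=(2\bar uv,u^2)$ satisfies $\|\mathcal N(U)\|_{\Hs^s}\ls\|U\|_{L^\infty}\|U\|_{\Hs^s}$, and $H^s$ is an algebra. The contraction principle gives a unique local solution, Lipschitz dependence on the data and persistence of regularity. By approximation with smooth data, the quantities \eqref{cons} are conserved. Since
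\[
\Big|\int u^2\bar v\Big|\ls\|u\|_{L^2}\|u\|_{H^1}\|v\|_{L^2},
\]
they bound the $\Hs^1$ norm.

Put $y(t)=e+\|U(t)\|_{\Hs^s}$. The Brezis--Gallou\"et inequality \cite{BG80} states that $\|U\|_{L^\infty}\le C\sqrt{\log y}$ when $U$ is bounded in $\Hs^1$. Hence $y(t)\le y(0)+C\int_0^ty\sqrt{\log y}$, which excludes blow-up. Negative times are treated in the same way.

Finally, let $(\kappa_j,U_{0,j})\to(\kappa,U_0)$. The linear flows are isometries, and they converge strongly, uniformly on $[-T,T]$. The set $\{\mathcal N(U(t)):|t|\le T\}$ is compact in $\Hs^s$. So Duhamel's formula gives
\[
\|U_j(t)-U(t)\|_{\Hs^s}\le o(1)+C\Big|\int_0^t\big(\|U_j\|_{\Hs^s}+\|U\|_{\Hs^s}\big)\|U_j-U\|_{\Hs^s}\,dt'\Big|
\]
uniformly on $[-T,T]$. Gronwall's inequality and a continuity argument finish the proof.
\end{proof}

\end{document}
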